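\documentclass[11pt]{article}
\usepackage[hmargin=1.2in,vmargin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\P}{\operatorname{\mathbf{P}}}
\newcommand{\E}{\operatorname{\mathbf{E}}}
\newcommand{\Var}{\operatorname{\mathbf{Var}}}
\newcommand{\Cov}{\operatorname{\mathbf{Cov}}}
\newcommand{\Dist}{\operatorname{\mathbf{D}}}
\DeclareMathOperator{\CONST}{CONST}
\DeclareMathOperator{\DICT}{DICT}
\DeclareMathOperator{\TWO}{TWO}
\DeclareMathOperator{\NONMANIP}{NONMANIP}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\sd}{sd}
\newcommand{\eps}{\epsilon}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title{The Isoperimetry of Manipulation -- Optimal Exponents in the
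Quantitative Gibbard--Satterthwaite Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a social choice function of $n$ voters and $q\ge3$ alternatives
whose distance from the non-manipulable functions is $\eps$. We show that
with probability at least $c\,\eps^2q^{-12}n^{-1/2}$ a uniformly random
profile can be manipulated by exchanging two adjacent alternatives in one
ballot. The exponents of $n$ and $\eps$ are optimal. Earlier bounds were of
order $\eps^2q^{-30}n^{-3}$ for neutral functions \cite{IKM} and
$\eps^{15}q^{-166}n^{-67}$ in general \cite{MR}.

When arbitrary manipulations are allowed, we remove the dependence on $q$
altogether. A neutral function is manipulable with probability at least
$c\,\eps n^{-1/2}$, where again both exponents are optimal, and a general one
with probability at least $c\,\eps^{O(1)}n^{-1/2}$.

The proofs apply vertex isoperimetric inequalities to families of moves that
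cannot change the outcome unless they reveal a manipulation.
\end{abstract}

\section{Introduction}

An election rule turns the rankings submitted by the voters into a winner. One
would like a rule under which nobody gains by misreporting a ranking, but it
has been known since the 1970s that only degenerate rules have this property.
This paper asks how rare the opportunities for such a gain can be made.

\paragraph{Manipulations.}
Let $L_q$ be the set of rankings of $[q]$. A \emph{social choice function} is
a map $f\colon L_q^n\to[q]$, and its inputs are called \emph{profiles}.

\begin{definition}[Manipulation point]
Profiles $x,y$ that agree outside a coordinate $i$ form a \emph{manipulation
pair} if $x_i$ ranks $f(y)$ above $f(x)$. We then call $x$ a
\emph{manipulation point}. It is an \emph{$r$-manipulation point} if $y_i$ can
be chosen to differ from $x_i$ only inside a block of $r$ consecutive
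positions.
\end{definition}

For nonempty $H\subseteq[q]$, let $\tp_H(x_i)$ be the member of $H$ that $x_i$
ranks highest.

\begin{theorem}[Gibbard--Satterthwaite \cite{Gib,Sat}]
The functions without manipulation points are the functions
$x\mapsto\tp_H(x_i)$, and the functions that choose between two fixed
alternatives by a monotone rule applied to the voters' preferences between
those two.
\end{theorem}

\paragraph{Quantitative social choice.}
A quantitative version of this theorem should say that a function far from
these examples has many manipulation points. Throughout, $x$ is a uniformly
random profile.

\begin{definition}
Put $\Dist(f,g)=\P(f(x)\ne g(x))$, and let $\Dist(f,G)$ be the least distance
from $f$ to a member of a class $G$. We use the classes $\CONST$ of constant
functions, $\TWO$ of functions with at most two values, $\DICT$ of functions
of a single voter, and $\NONMANIP$ of functions without manipulation points.
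\end{definition}

The meaning of $\NONMANIP$ is that of \cite{MR}; in \cite{IKM} the name
denotes the larger class $\DICT\cup\TWO$. A function is \emph{neutral} if it
commutes with renaming the alternatives.

\subsection{Our results}

Isaksson, Kindler and Mossel \cite{IKM} proved that if $q\ge4$, $f$ is neutral
and $\Dist(f,\DICT)\ge\eps$, then $x$ is a $4$-manipulation point with
probability at least $\eps^2/(10^4n^3q^{30})$. Our first theorem gives the
correct exponents of $n$ and $\eps$, needs no neutrality, and uses only
$2$-manipulations. In all statements $n\ge1$, $q\ge3$, and $c>0$ is an absolute
constant.

\begin{theorem}[adjacent manipulations]\label{thm:A}
Let $\eps=\Dist(f,\NONMANIP)$ and $\sigma=\Dist(f,\CONST)\ge\eps$. Let $M_i$ be
the set of profiles at which voter $i$ gains by exchanging two adjacent
alternatives. Then
\begin{equation}\label{eq:margulis}
\P\Big(\bigcup_iM_i\Big)\cdot\sum_i\P(M_i)\ge
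\Big(\frac{c\,\eps\sigma}{q^{12}}\Big)^2 .
\end{equation}
In particular,
\[
\P(x\text{ is a $2$-manipulation point})\ge
\frac{c\,\eps\sigma}{q^{12}\sqrt n}\ge\frac{c\,\eps^2}{q^{12}\sqrt n}.
\]
\end{theorem}

A neutral function has $\sigma\ge2/3$ and $\Dist(f,\TWO)\ge1/3$, and hence
$\Dist(f,\NONMANIP)\ge\Dist(f,\DICT)/3$. Under the hypotheses of \cite{IKM} the
bound is therefore of order $\eps/(q^{12}\sqrt n)$. We also obtain bounds for a
blind attempt at manipulation.

\begin{corollary}[manipulation pairs]\label{cor:pairs}
Obtain $y$ from $x$ by changing the ranking of a uniformly random voter. Then
$(x,y)$ is a manipulation pair with probability at least
$c\,\eps\sigma/(nq^{13})$ if the change is a random adjacent exchange, and at
least $c\,\eps\sigma/(nq^{14})$ if the ranking is resampled uniformly.
\end{corollary}

The second bound answers the first open problem of \cite{IKM}. That paper also
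asks whether the fraction of manipulation points has to deteriorate with $q$.
It does not.

\begin{theorem}[no dependence on $q$]\label{thm:B}
There is an absolute constant $K$ such that, with
$\eps=\Dist(f,\NONMANIP)$ and $\eta=\Dist(f,\TWO)$,
\[
\P(x\text{ is a manipulation point})\ge
\frac{c\,\eps\,\max(\eps,\eta)^K}{\sqrt n}.
\]
In particular, after decreasing $c$, every neutral $f$ satisfies
\[
\P(x\text{ is a manipulation point})\ge\frac{c\,\eps}{\sqrt n}.
\]
\end{theorem}

Two examples show that the exponents in Theorem~\ref{thm:A} and in the neutral
bound cannot be improved. Fix $\alpha\le1/10$ and let $n$ be large.

First, for any $q\ge3$, let $B$ be the event that at least $t$ of the first
$n/2$ voters prefer $2$ to $1$, and $B'$ the event that at least $t$ of the
other voters prefer $3$ to $1$. Choose $t$ so that both have probability
$\alpha+o(1)$. Elect $2$ on $B$, elect $3$ on $B'\setminus B$, and elect $1$
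otherwise. Then $\eps\ge\alpha/2$. A manipulation requires that $B'$ holds and
that the count defining $B$ is $t-1$ or $t$. By the local central limit theorem
this has probability $O(\alpha^2\sqrt{\log(1/\alpha)/n})$.

Second, let $q=3$ and call an alternative vetoed if at least $t>(n-1)/3$ of the
voters $2,\dots,n$ rank it last, with $t$ chosen to give this probability
$\alpha+o(1)$. Let voter $1$ pick her favorite among the alternatives that are
not vetoed. This rule is neutral and has $\eps=\alpha+o(1)$. It is manipulable
only when one of the three counts is $t-1$ or $t$, which has probability
$O(\alpha\sqrt{\log(1/\alpha)/n})$.

For non-neutral functions we do not obtain the exponent $2$ and independence of
$q$ simultaneously. The value of $K$ given by our proof is large.

\subsection{History and related work}

The quantitative problem was posed by Friedgut, Kalai and Nisan. In the journal
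version with Keller \cite{FKKN} they show, for $q=3$ and functions $\eps$-far
from $\DICT\cup\TWO$, that resampling a random voter gives a manipulation pair
with probability $\Omega(\eps^6/n)$, or $\Omega(\eps^2/n)$ under neutrality.
They conjecture an extension to all $q$ with a polynomial loss in $q$.
Corollary~\ref{cor:pairs} gives this extension with the factor $1/n$ intact,
and lowers the two exponents of $\eps$ to $2$ and $1$.

For more alternatives, Xia and Conitzer \cite{XC} treated rules satisfying
several additional axioms, and Dobzinski and Procaccia \cite{DP} treated two
voters. After \cite{IKM}, Mossel and R\'acz \cite{MR} removed neutrality and
proved the lower bound $\eps^{15}/(10^{39}n^{67}q^{166})$ for $4$-manipulation
points. As far as we know, \cite{FKKN,IKM,MR} contain the best previous bounds.
Falik and Friedgut \cite{FF} used spectral methods for a different relaxation
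of the theorem. The qualitative fact that adjacent exchanges suffice to detect
manipulability is known; see Carroll \cite{Car}. Our examples are in the spirit
of Keller's threshold examples for Arrow's theorem \cite{Kel}.

\subsection{Techniques}

The proofs in \cite{IKM,MR} look for places where three outcomes meet. For
plurality with three alternatives such places have measure of order $1/n$, so
counting them cannot give $1/\sqrt n$. We instead view the manipulation points
as a vertex separator, and deduce global structure from its being small.

\paragraph{Pairwise contests.}
As observed in \cite{IKM}, away from manipulation points an adjacent exchange
of $a$ and $b$ can only move the outcome between $a$ and $b$. We combine this
with the directed form of Margulis' inequality \cite{Mar} due to Chakrabarty
and Seshadhri \cite{CS}. Unless one voter often has three options, the
indicator that $a$ wins turns out to be nearly a sum of monotone integer-valued
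functions, one for each opponent of $a$. Harris' inequality then shows that
essentially only one pair of alternatives is in competition.

\paragraph{Nested sets.}
Adjacent exchanges cost powers of $q$. For Theorem~\ref{thm:B} we generate
rankings from random utilities and resample whole classes of alternatives. With
three classes, the sets of opposing utilities that one class defeats are
roughly nested, so two independent samples often give nearly the same set. But
each set is determined by comparisons with the utilities of its own winner.
These two facts force the set to depend mostly on one voter.

\paragraph{Borrowed ideas.}
The use of Harris' inequality to obtain independence of irrelevant alternatives
comes from \cite{FKKN}. Local dictators and one-voter estimates are central in
\cite{MR}, and option sets are a classical tool \cite{BP}.
Lemma~\ref{lem:options} uses the sorting paths and the symmetry argument of
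\cite{IKM}. Lemma~\ref{lem:smooth} adapts the noise-operator approach to
isoperimetry; see for example \cite{IHV,EKLM}.

\subsection{Organization of the paper}

Sections~\ref{sec:setup} and~\ref{sec:dict} contain material common to both
proofs. Theorem~\ref{thm:A} and Corollary~\ref{cor:pairs} occupy
Sections~\ref{sec:bdry}--\ref{sec:first}, and Theorem~\ref{thm:B} occupies
Sections~\ref{sec:refined} and~\ref{sec:nested}. Section~\ref{sec:open} lists
open problems.

\section{Setup and notation}\label{sec:setup}

\paragraph{Rankings.}
The symbols $\lesssim$ and $O(\cdot)$ hide absolute constants only. Let $f_S$
be the indicator of $f(x)\in S$, let $\mu_S=\E f_S$, and write $f_a,\mu_a$ when
$S=\{a\}$. Put $x_i^{ab}=1$ if $x_i$ ranks $a$ above $b$ and $x_i^{ab}=-1$
otherwise, and let $x^{ab}=(x_i^{ab})_{i\le n}$.

When convenient we generate $x$ from independent \emph{utilities} $u_i(a)$,
uniform on $[0,1]$, with higher utility meaning higher rank. We write $u(S)$
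for the utilities of all voters for the alternatives in $S$. Harris' inequality
\cite{Har} states that increasing functions of independent real variables have
nonnegative covariance. It applies to increasing functions of
$(x^{ab})_{b\ne a}$ for fixed $a$, since these increase in $u(a)$ and decrease
in all other utilities.

\paragraph{Projections.}
Norms are $L^2$ norms unless marked otherwise, and inequalities between
operators refer to quadratic forms. We write $h=\sum_{T\subseteq[n]}h^{=T}$ for
the orthogonal (Efron--Stein) decomposition in which $h^{=T}$ depends only on
the voters in $T$ and has mean zero in each of them.

For one voter, let $P_a$ be conditional expectation given the set of
alternatives ranked above $a$, and let $E_{ab}$ be conditional expectation given
the order of $a$ and $b$. Note that $P_a$ fixes the indicator of $\tp_H=a$, for
every $H$. If $R$ is a one-voter conditional expectation, then $R^I$ applies it
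to every voter in $I$; we abbreviate $R^{\{i\}}$ to $R^i$ and $R^{[n]}$ to $R$.
All these operators commute with $h\mapsto h^{=T}$.

\begin{lemma}\label{lem:angle}
Let $a,b,c$ be distinct.
\begin{enumerate}[(a)]
\item For every $I\subseteq[n]$,
$(1-P_a^I)+(1-P_b^I)\ge\frac12(1-E_{ab}^I)$.
\item On mean-zero functions of one voter,
$(1-P_a)+(1-P_b)+(1-P_c)\ge\frac16$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider one voter and condition on $a$ being above $b$. Let $S$ be the set
above $a$ and $S'$ the set below $b$. The pair $(S,S')$ is exchangeable, so the
operator $\psi\mapsto\E[\psi(S)\mid S'=\cdot\,]$ is self-adjoint. For
$U\subseteq[q]\setminus\{a,b\}$,
\[
\P(U\subseteq S\mid S')=\frac1{|U|+1}\prod_{d\in U}\big(1-1_{\{d\in S'\}}\big).
\]
The operator is thus triangular in the basis of monomials, with eigenvalues
$(-1)^{|U|}/(|U|+1)$. Its norm on mean-zero functions is $1/2$, which shows
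that $\|P_aP_b-E_{ab}\|\le1/2$.

The operator $P_aP_b$ is the identity on the range of $E_{ab}$ and preserves the
orthogonal complement. Taking tensor powers gives
$\|P_a^IP_b^I-E_{ab}^I\|\le1/2$. Since $\|P+P'\|\le1+\|PP'\|$ for orthogonal
projections, (a) follows.

The bits $x_i^{ab}$ and $x_i^{ac}$ have correlation $1/3$, so
$(1-E_{ab})+(1-E_{ac})\ge2/3$ on mean-zero functions of one voter. Adding (a)
for the pairs $a,b$ and $a,c$ gives (b).
\end{proof}

\section{Local Dictators}\label{sec:dict}

We show here that a voter who often chooses among three or more alternatives is
nearly a dictator. The error is measured by
\begin{equation}\label{eq:E}
\cE(f)=\sum_a\sum_{T\ne\emptyset}\frac1{|T|}\sum_{j\in T}
\|(1-P_a^j)f_a^{=T}\|^2\ \le\ \sum_a\|(1-P_a)f_a\|^2 .
\end{equation}

\begin{lemma}\label{lem:dict}
Fix a voter $i$ and nonempty sets $H=H(x_{-i})\subseteq[q]$ depending on the
other voters. Put $\beta=\P(f(x)\ne\tp_H(x_i))$. Then
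\[
\P(|H|\ge3)\cdot\Dist(f,\NONMANIP)\lesssim\cE(f)+\beta .
\]
\end{lemma}

\begin{proof}
Let $g_a$ be the indicator of $\tp_H(x_i)=a$. The quadratic form
\[
\cE_a(h)=\sum_{T\not\subseteq\{i\}}\frac1{|T\setminus\{i\}|}
\sum_{j\in T\setminus\{i\}}\|(1-P_a^j)h^{=T}\|^2
\]
acts only on the variables $x_{-i}$ and is at most $\|h\|^2$. Since
$\sum_a\cE_a(f_a)\le2\cE(f)$ and $\sum_a\|f_a-g_a\|^2=2\beta$, we have
$\sum_a\cE_a(g_a)\lesssim\cE(f)+\beta$.

Condition on $u_i(a)=p$. For $b\ne a$ write
$1_{\{u_i(b)<p\}}=p+\sqrt{p(1-p)}\,\chi_b$. The $\chi_b$ are independent with
mean $0$ and variance $1$, and
\[
g_a=1_{\{a\in H\}}\prod_{b\in H\setminus\{a\}}\big(p+\sqrt{p(1-p)}\,\chi_b\big).
\]
For a triple $U=\{a,b,c\}$, the coefficient of $\chi_b\chi_c$ is
\[
w_{U,p}(H)=1_{\{U\subseteq H\}}\,p^{|H|-2}(1-p).
\]
This function of $x_{-i}$ is the same for all three choices of $a\in U$. By
Lemma~\ref{lem:angle}(b) and orthogonality,
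\begin{equation}\label{eq:w}
\frac16\int_0^1\sum_{|U|=3}\Var w_{U,p}\,dp
\le\int_0^1\sum_{|U|=3}\sum_{a\in U}\cE_a(w_{U,p})\,dp
\le\sum_a\cE_a(g_a).
\end{equation}

Put $d(H,H')=|H\triangle H'|/|H\cup H'|$, and suppose that
$k=|H|\ge\max(3,|H'|)$. At least $\frac13|H\setminus H'|\binom{k-1}2$ triples
lie in $H$ but not in $H'$, and $\int_0^1p^{2k-4}(1-p)^2dp\ge1/(4k^3)$. Hence
\[
\int_0^1\sum_{|U|=3}\big(w_{U,p}(H)-w_{U,p}(H')\big)^2dp
\gtrsim\frac{|H\setminus H'|}{k}\ge\frac{d(H,H')}2 .
\]
If $H'$ is an independent copy of $H$, then \eqref{eq:w} gives
$\E[1_{\{|H'|\ge3\}}d(H,H')]\lesssim\cE(f)+\beta$. So some fixed nonempty $H'$
satisfies $\P(|H|\ge3)\,\E d(H,H')\lesssim\cE(f)+\beta$. Finally, $\tp_H$ and
$\tp_{H'}$ agree whenever the top of $H\cup H'$ lies in $H\cap H'$. Thus $f$ is
within $\beta+\E d(H,H')$ of $\tp_{H'}(x_i)$.
\end{proof}

\section{Boundaries}\label{sec:bdry}

In Sections~\ref{sec:bdry}--\ref{sec:first} the sets $M_i$ are those of
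Theorem~\ref{thm:A}, and
\[
M=\bigcup_iM_i,\qquad \delta=\Big(\P(M)\sum_i\P(M_i)\Big)^{1/2}.
\]
Following \cite{IKM}, let $[a:b]$ exchange $a$ and $b$ in a ranking where they
are adjacent, and fix all other rankings. We write $[a:b]_i$ for its action on
voter $i$.

\begin{lemma}[\cite{IKM}]\label{lem:local}
Suppose that $a$ is directly above $b$ in $x_i$, that $y=[a:b]_ix$, and that
$x,y\notin M_i$. Then either $f(x)=f(y)$, or $f(x)=a$ and $f(y)=b$.
\end{lemma}

\begin{proof}
If the outcomes differ, then $x_i$ ranks $f(x)$ above $f(y)$ and $y_i$ does the
opposite.
\end{proof}

For $e=\{a,b\}$ let $\Pi_e$ be the one-voter projection that averages over the
identity and $[a:b]$. Put $D_e^I=1-\Pi_e^I$ and $D_e=D_e^{[n]}$. The orbits of
the maps $[a:b]_i$ will be called \emph{$e$-cubes}. The $e$-cube through $x$
has coordinates $x_i^{ab}$, $i\in J$, where $J$ is the set of voters who rank
$a$ and $b$ adjacently. The set $J$ contains each voter independently with
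probability $2/q$, and is independent of $x^{ab}$. The quantity $\|D_eh\|^2$ is
the expected variance of $h$ on this cube.

\begin{lemma}\label{lem:gap}
For every $h\colon L_q^n\to\mathbb R$ and every $a$,
\[
\Var h\le q^2\sum_e\|D_eh\|^2,\qquad
\|(1-P_a)h\|^2\le q^2\sum_{e\not\ni a}\|D_eh\|^2 .
\]
\end{lemma}

\begin{proof}
Let $s_k$ exchange positions $k$ and $k+1$. On $L_m$ the operator
$\sum_k(1-s_k)$ has spectral gap $2-2\cos(\pi/m)\ge4/m^2$ \cite{Bac,CLR}. For
one voter $\sum_eD_e=\frac12\sum_k(1-s_k)$, which gives the first inequality.
The second follows by applying the gap to the blocks above and below $a$.

For $n$ voters, decompose $h$ according to the joint eigenspaces of
$P_a^1,\dots,P_a^n$. These are preserved by $D_e$ when $a\notin e$. On an
eigenspace where $P_a^i=0$, use $D_e\ge D_e^i$ and the one-voter bound. This
proves the second inequality. The first is proved in the same way using the
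components $h^{=T}$.
\end{proof}

Our isoperimetric input is the dichotomy theorem of Chakrabarty and Seshadhri.

\begin{theorem}[\cite{CS}]\label{thm:CS}
Let $g\colon\{-1,1\}^m\to\{0,1\}$ have distance $\alpha$ from the increasing
functions. If $g$ decreases along $N$ edges, and the largest matching among
these edges has size $N'$, then $NN'\gtrsim\alpha^24^m$.
\end{theorem}

Suppose that every decreasing edge in direction $i$ has an endpoint in a set
$V_i$. Then $N\le\sum_i|V_i|$ and $N'\le|\bigcup_iV_i|$, so
\begin{equation}\label{eq:CS}
\alpha\lesssim\Big(\P\Big(\bigcup_iV_i\Big)\sum_i\P(V_i)\Big)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:cubes}
Let $e=\{a,b\}$.
\begin{enumerate}[(a)]
\item On the $e$-cube through $x$, the expected distance of $f_a$ from the
increasing functions of $x^{ab}$ is $O(\delta)$.
\item If $|S\cap e|\ne1$, then $\|D_ef_S\|^2\lesssim\delta$.
\item $\|(1-P_a)f_a\|^2\lesssim q^4\delta$.
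\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:local}, inequality \eqref{eq:CS} applies to $f_a$ on each
cube, with $V_i$ the trace of $M_i$. Averaging with Cauchy--Schwarz gives (a).

In (b) the same argument approximates $f_S$ on each cube both by an increasing
Boolean function and by a decreasing one. These have nonpositive covariance by
Harris' inequality. So the variance of $f_S$ on the cube is at most the sum of
the two approximation errors. Part (c) follows from (b) and
Lemma~\ref{lem:gap}.
\end{proof}

Next we give each voter an approximate set of options.

\begin{lemma}\label{lem:options}
There are nonempty sets $H_i=H_i(x_{-i})$ such that the events
$Z_i=\{f(x)\ne\tp_{H_i}(x_i)\}$ satisfy
\[
\P(Z_i)\le2q^3\delta,\qquad
\sum_i\|\P(Z_i\mid x_i)\|^2\le4q^6(\delta+\delta^2).
\]
\end{lemma}

\begin{proof}
Given a ranking $y$ and an alternative $d$, define a random path of adjacent
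exchanges as follows. Move $d$ to the top, choose a uniform ranking with $d$ on
top, and reach it by moving its second, third, \dots\ alternatives up into
place. The path has at most $q^2$ vertices. Let $\Gamma(y,z)$ be the expected
number of visits to $z$, summed over $d$. The row sums of $\Gamma$ are at most
$q^3$. Renaming alternatives preserves $\Gamma$ and acts transitively on $L_q$,
so the column sums equal the row sums. Thus $\Gamma$ has norm at most $q^3$ on
both $L^1$ and $L^2$.

Fix $x_{-i}$ and regard $f$ as a function of $x_i$. Let $H$ consist of the
alternatives $d$ that win on at least half of the rankings with $d$ on top.
Take $H_i=H$, or any singleton if $H$ is empty. We claim that
\begin{equation}\label{eq:dom}
1_{Z_i}\le2\,\Gamma1_{M_i},
\end{equation}
where $\Gamma$ acts on voter $i$. Let $x\in Z_i$ and $a=f(x)$.

If $a\notin H$, use the path for $d=a$. If it avoids $M_i$, the outcome stays
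$a$ by Lemma~\ref{lem:local}; this has probability less than $1/2$. If
$a\in H$, use the path for $d=\tp_H(x_i)$, which is above $a$. If it avoids
$M_i$, the outcome stays $a$ while $d$ rises, and cannot become $d$ afterwards;
this has probability at most $1/2$. This proves \eqref{eq:dom}.

The first assertion follows since $\P(M_i)\le\delta$. For the second, average
\eqref{eq:dom} over $x_{-i}$ and note that
\[
\sum_i\|\P(M_i\mid x_i)\|^2
\le\sum_i\big\langle1_{M_i},\P(M)+1_M^{=\{i\}}\big\rangle\le\delta^2+\delta
\]
by Cauchy--Schwarz.
\end{proof}

\section{Construction of Pairwise Contests}\label{sec:pair}

In this section we assume, for a sufficiently small absolute constant $c_0$,
that
\begin{equation}\label{eq:assume}
\delta\le c_0q^{-12}\qquad\text{and}\qquad
\P(|H_i|\ge3)\le1/4\quad\text{for all }i.
\end{equation}
We first show that the effect of exchanging $a$ and $b$ is described by a
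function of $x^{ab}$.

\begin{lemma}\label{lem:G}
For each $e=\{a,b\}$ there is a real function $G$ of $x^{ab}$ such that
$\|D_e(f_a-G)\|^2\lesssim q^6\delta$.
\end{lemma}

\begin{proof}
\emph{Components involving at least two voters.}
Let $I\subseteq[n]$. By Lemma~\ref{lem:cubes}(c), $D_e^If_a$ is within squared
distance $O(q^4\delta)$ of the range of $P_a^{I^c}$. The same holds for the
range of $P_b^{I^c}$, because $\|D_e^If_a+D_e^If_b\|^2\lesssim\delta$.
Lemma~\ref{lem:angle}(a) gives
\[
\|D_e^I(1-E_{ab}^{I^c})f_a\|^2\lesssim q^4\delta .
\]
A uniformly random $I$ splits a given set $T$ with $|T|\ge2$ into two nonempty
parts with probability at least $1/2$. We can therefore choose such splittings
$T=T_1\cup T_2$ so that, writing $D_k=D_e^{T_k}$ and $E_k=E_{ab}^{T_k}$, the
numbers
\[
\nu_T=\|D_1(1-E_2)f_a^{=T}\|^2+\|D_2(1-E_1)f_a^{=T}\|^2
\]
have sum $O(q^4\delta)$.

Fix $T$, and let $\chi_k=\prod_{i\in T_k}x_i^{ab}$ and $d_k=D_k\chi_k$. Then
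$\|d_k\|^2=1-(1-2/q)^{|T_k|}\ge2/q$. There are functions $\psi_k$ of the voters
in $T_k$ with
\[
D_1E_2f_a^{=T}=\psi_1\otimes\chi_2,\qquad
D_2E_1f_a^{=T}=\chi_1\otimes\psi_2 .
\]
Both $\psi_1\otimes d_2$ and $d_1\otimes\psi_2$ are within $\sqrt{\nu_T}$ of
$D_1D_2f_a^{=T}$. Writing $\psi_k=t_kd_k+\psi_k^\perp$ with
$\psi_k^\perp\perp d_k$, we get
\[
(t_1-t_2)^2\|d_1\|^2\|d_2\|^2+\|\psi_1^\perp\|^2\|d_2\|^2
+\|d_1\|^2\|\psi_2^\perp\|^2\le4\nu_T .
\]
Hence $\|\psi_k-t_1d_k\|^2\le2q\nu_T$, and so
$\|D_k(f_a^{=T}-t_1\chi_1\chi_2)\|^2\lesssim q\nu_T$, for $k=1,2$. Now use
$D_e^T\le D_1+D_2$ and sum over $T$. This produces a function $G'$ of $x^{ab}$
with
\[
\Big\|D_e\Big(\sum_{|T|\ge2}f_a^{=T}-G'\Big)\Big\|^2\lesssim q^5\delta .
\]

\emph{Components involving one voter.}
Let $\phi_i(x_i)=\P(\tp_{H_i}(x_i)=a\mid x_i)$. By Lemma~\ref{lem:options},
$\sum_i\|f_a^{=\{i\}}-(\phi_i-\E\phi_i)\|^2\lesssim q^6\delta$. Thus
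\[
r=f_a-G'-\sum_i\phi_i\qquad\text{satisfies}\qquad\|D_er\|^2\lesssim q^6\delta .
\]
For a ranking $y$ with $a$ directly above $b$, put
$g_i(y)=\phi_i(y)-\phi_i([a:b]y)$. This is the probability that $H_i$ contains
$a$ and $b$ and nothing that $y$ ranks above them. It lies between
$\P(H_i=e)$ and $\P(H_i=e)+\P(|H_i|\ge3)$, so by \eqref{eq:assume} it varies by
at most $1/4$.

Obtain $x'$ from $x$ by giving each voter who ranks $a,b$ adjacently a fresh
uniform ranking in which they are adjacent in the same order. Obtain
$\tilde x,\tilde x'$ from $x,x'$ by applying $[a:b]$ to one common, uniformly
random set of voters. All four profiles are uniform. Put
\[
\Delta h=h(x)-h(\tilde x)-h(x')+h(\tilde x').
\]
Then $\E(\Delta r)^2\le8\|D_er\|^2$ and $\Delta G'=0$. The variables
$\xi_i=\Delta\phi_i$ are independent and symmetric, with $|\xi_i|\le1/4$ and
$\E\xi_i^2=\frac2q\Var g_i$. For $|t|\le1/4$ we have
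$0\le\cos2\pi t\le1-16t^2$. Since $\Delta f_a$ is an integer,
\[
1-O(q^6\delta)\le\E\cos(2\pi\Delta r)=\prod_i\E\cos(2\pi\xi_i)
\le\exp\Big(-16\sum_i\E\xi_i^2\Big).
\]
As $q^6\delta$ is small, $\sum_i\E\xi_i^2\lesssim q^6\delta$. With
$m_i=\frac12\E g_i$ we have
\[
\|D_e(\phi_i-m_ix_i^{ab})\|^2=\frac1{2q}\Var g_i=\frac14\E\xi_i^2 ,
\]
and the functions on the left are orthogonal for different $i$. So
$G=G'+\sum_im_ix_i^{ab}$ is as required.
\end{proof}

We now make these functions integer-valued and monotone, and add them up.

\begin{proposition}\label{prop:Y}
There are integers $k_a$ and increasing integer-valued functions $Y_{ab}$ of
$x^{ab}$, with $Y_{ba}=-Y_{ab}$, such that for every $a$,
\[
\P\Big(f_a\ne k_a+\sum_{b\ne a}Y_{ab}\Big)\lesssim q^{10}\delta .
\]
\end{proposition}

\begin{proof}
Fix $e=\{a,b\}$, take $G$ from Lemma~\ref{lem:G}, and let
$U=\exp(2\pi\mathrm iG)=\exp(2\pi\mathrm i(G-f_a))$. Then
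$\|D_eU\|^2\lesssim q^6\delta$. Since $U$ is a function of $x^{ab}$,
\[
\|D_eU\|^2=\sum_T\big(1-(1-2/q)^{|T|}\big)\|U^{=T}\|^2\ge\frac2q\Var U .
\]
So $\|U-\exp(2\pi\mathrm it)\|^2\lesssim q^7\delta$ for some real $t$. Let
$Y'_{ab}$ be the integer nearest to $G-t$. Then
$\|G-t-Y'_{ab}\|^2\lesssim q^7\delta$, and hence
\begin{equation}\label{eq:Yprime}
\|D_e(f_a-Y'_{ab})\|^2\lesssim q^7\delta .
\end{equation}
Put $Y'_{ba}=-Y'_{ab}$. By Lemma~\ref{lem:cubes}(b), \eqref{eq:Yprime} also
holds with $a$ and $b$ interchanged.

Exchanges of other pairs do not affect $Y'_{ab}$. Lemmas~\ref{lem:gap}
and~\ref{lem:cubes}(b) therefore give
$\Var(f_a-\sum_bY'_{ab})\lesssim q^{10}\delta$. This function is
integer-valued, so it equals some integer $k_a$ outside an event of probability
$O(q^{10}\delta)$.

It remains to make $Y'=Y'_{ab}$ increasing. For $J\subseteq[n]$, let $d_J$ be
its $L^1$ distance from the functions on $\{-1,1\}^n$ that increase in the
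coordinates in $J$. On each $e$-cube, the $L^1$ distance of the integer-valued
function $f_a-Y'$ from the constants is at most twice its variance. By
\eqref{eq:Yprime} and Lemma~\ref{lem:cubes}(a), $\E d_J\lesssim q^7\delta$ for a
random $J$ of density $2/q$. Since $d_J$ increases with $J$, a random partition
of the voters shows that there are blocks $J_1,\dots,J_q$ with
$\sum_kd_{J_k}\lesssim q^8\delta$.

We use the sorting operation of \cite{GGLRS}. Sorting the two values on every
edge in direction $j$ is an $L^1$ contraction. It fixes functions that increase
in $j$, and preserves monotonicity in the other directions. Let $S_k$ sort
successively in all directions of $J_k$. Then $\|Y'-S_kY'\|_1\le2d_{J_k}$. The
function $Y_{ab}=S_1\cdots S_qY'$ is increasing and integer-valued, and by
telescoping
\[
\P(Y_{ab}\ne Y')\le\|Y_{ab}-Y'\|_1\le2\sum_kd_{J_k}\lesssim q^8\delta .
\]
Setting $Y_{ba}=-Y_{ab}$ and taking a union bound over $b$ completes the proof.
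\end{proof}

\section{Manipulation Points and the First Theorem}\label{sec:first}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We show that $\eps\sigma\lesssim q^{12}\delta$. This is \eqref{eq:margulis},
and the second assertion follows because $\delta\le\sqrt n\,\P(M)$.

If $\delta>c_0q^{-12}$ there is nothing to prove. If $\P(|H_i|\ge3)>1/4$ for
some $i$, then \eqref{eq:E} and Lemmas~\ref{lem:dict}, \ref{lem:cubes}(c)
and~\ref{lem:options} give $\eps\lesssim q^5\delta$. So assume
\eqref{eq:assume}. By Proposition~\ref{prop:Y}, each of the identities
\begin{equation}\label{eq:sum}
f_a=k_a+\sum_{b\ne a}Y_{ab}
\end{equation}
fails with probability at most $\zeta=O(q^{10}\delta)$, and we may assume
$q\zeta<1/2$. By shifting the $Y_{ab}$ by integers and adjusting the $k_a$, we
arrange that $0$ is a median of each $Y_{ab}$.

\emph{Case 1: $\P(Y_{ab}\ge1)\ge1/(4q)$ for some $a,b$.}
Let $W=k_a+\sum_{d\ne a,b}Y_{ad}$. Since $f_a\in\{0,1\}$, Harris' inequality
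gives
\[
\P(Y_{ab}\ge1)\P(W\ge1)\le\zeta,\qquad\P(Y_{ab}\le0)\P(W\le-1)\le\zeta .
\]
Likewise, for $W'=k_b+\sum_{d\ne a,b}Y_{bd}$,
\[
\P(Y_{ba}\ge0)\P(W'\ge2)\le\zeta,\qquad\P(Y_{ba}\le-1)\P(W'\le0)\le\zeta .
\]
Outside an event of probability $O(q\zeta)$ we thus have $W=0$ and $W'=1$, and
so $f_a=Y_{ab}$ and $f_b=1-Y_{ab}$. The rule that elects $a$ if $Y_{ab}\ge1$
and $b$ otherwise is non-manipulable. Hence $\eps\lesssim q\zeta$.

\emph{Case 2: $\P(Y_{ab}\ge1)<1/(4q)$ for all $a,b$.}
For each $a$, all the $Y_{ab}$ vanish simultaneously with probability at least
$1/2$, so $k_a\in\{0,1\}$. Summing \eqref{eq:sum} over $a$, at a profile where
all the identities hold, gives $\sum_ak_a=1$. Say $k_1=1$.

For $a\ne1$ and $b\ne a$, Harris' inequality gives
\[
\tfrac12\P(Y_{ab}\le-1)\le
\P\Big(Y_{ab}\le-1,\ \sum_{d\ne a,b}Y_{ad}\le0\Big)\le\zeta .
\]
So, outside an event of probability $O(q^2\zeta)$, all identities
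\eqref{eq:sum} hold and $Y_{ab}\ge0$ whenever $a\ne1$. Antisymmetry then forces
$Y_{ab}=0$ for $a,b\ne1$. Thus, off this event, an alternative $a\ne1$ wins
exactly when $B_a=\{Y_{a1}\ge1\}$ occurs.

All the events $B_a$ are decreasing in $(x^{1a})_{a\ne1}$. If $S,S'$ partition
$[q]\setminus\{1\}$, Harris' inequality for $\bigcup_{a\in S}B_a$ and
$\bigcup_{a\in S'}B_a$ gives $\mu_S\mu_{S'}\lesssim q^2\zeta$. Let $2$ be the
likeliest outcome other than $1$. Averaging over a uniformly random partition,
\[
(1-\mu_1)(1-\mu_1-\mu_2)\le\sum_{a\ne1}\mu_a(1-\mu_1-\mu_a)
=4\E\mu_S\mu_{S'}\lesssim q^2\zeta .
\]
Now $\sigma\le1-\mu_1$. Comparing $f$ with the rule that elects $2$ on $B_2$
and $1$ otherwise gives $\eps\le1-\mu_1-\mu_2+O(q^2\zeta)$. Therefore
$\eps\sigma\lesssim q^2\zeta\lesssim q^{12}\delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pairs}]
By \eqref{eq:margulis}, $\sum_i\P(M_i)\gtrsim\eps\sigma/q^{12}$, which gives the
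first bound.

For the second, fix $i$ and $x_{-i}$, and take probabilities over voter $i$.
Let $m_b$ be the probability that $b$ wins, and $p_b$ the probability that
$x_i$ ranks $b$ above the winner. Resampling succeeds with probability
$s=\sum_bm_bp_b$. Let $H=\{b:m_b\ge1/(2q)\}$. For $b\notin H$ we have
$p_b\ge1/q-m_b\ge1/(2q)$. Hence
\[
\P(f\ne\tp_H)\le\sum_{b\notin H}m_b+\sum_{b\in H}p_b\le2qs .
\]
Every point of $M_i$ is equal or adjacent to a ranking where $f\ne\tp_H$. So
$M_i$ has conditional probability at most $2q^2s$. Now average over $i$ and
$x_{-i}$.
\end{proof}

\section{Boundaries in Product Spaces}\label{sec:refined}

To avoid losses in $q$ we need an isoperimetric inequality that treats a whole
ranking as one coordinate. On a product probability space
$\Omega=\prod_{i=1}^n\Omega_i$, let $N_\rho$ be the operator that keeps each
coordinate with probability $\rho$ and otherwise resamples it. Let
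$N_\rho^{-i}$ do this to all coordinates except $i$.

\begin{lemma}\label{lem:smooth}
Let $F,F_1,\dots,F_n$ map $\Omega$ to the Euclidean unit ball of $\mathbb R^k$
and agree outside a set $M$. Let
$\mathcal C_i\subseteq L^2(\Omega_i;\mathbb R^k)$ be a closed convex set
containing the constants and all the functions $F_i(\cdot,x_{-i})$. Let
$z_i(\rho,x)$ be the distance from $N_\rho^{-i}F(\cdot,x_{-i})$ to
$\mathcal C_i$. Then
\[
\int_0^1\sum_i\E z_i^2\,d\rho\le32\sqrt n\,\P(M).
\]
\end{lemma}

\begin{proof}
Put $s=1-\rho$. Fix $x$, and let $y$ be its noisy copy. For a function $h$, the
variables $\E[h(y)\mid y_i]-\E h(y)$ are orthogonal projections of $h(y)$ onto
mutually orthogonal spaces. Since $y_i$ is a fresh sample with probability $s$,
Bessel's inequality gives
\begin{equation}\label{eq:bessel}
\sum_i\big\|N_\rho^{-i}h(\cdot,x_{-i})-N_\rho h(x)\big\|^2_{L^2(\Omega_i)}
\le\frac{N_\rho|h|^2(x)}s .
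\end{equation}
Taking $h=F$ shows that $\sum_iz_i^2\le1/s$.

On the other hand $N_\rho^{-i}F_i(\cdot,x_{-i})\in\mathcal C_i$ by convexity, so
$z_i\le2\|N_\rho^{-i}1_M(\cdot,x_{-i})\|$. With $m=N_\rho1_M(x)$, inequality
\eqref{eq:bessel} for $h=1_M$ gives $\sum_iz_i^2\le8(nm^2+m/s)$. Combining the
two bounds,
\[
\sum_iz_i^2\le8\min(1/s,\,nm^2)+8m/s\le8m\big(\sqrt{n/s}+1/s\big).
\]
For $s\ge1/n$ the expectation is at most $16\sqrt{n/s}\,\P(M)$. For $s<1/n$
this bound follows from $\E z_i^2\le4\P(M)$. Integrate over $s$.
\end{proof}

If $\mathcal C_i$ is a subspace and $Q_i$ projects onto its orthogonal
complement, then $\E z_i^2=\sum_{T\ni i}\rho^{2|T|-2}\|Q_iF^{=T}\|^2$. In this
case the lemma gives
\begin{equation}\label{eq:smooth}
\sum_{T\ne\emptyset}\frac1{|T|}\sum_{i\in T}\|Q_iF^{=T}\|^2
\le64\sqrt n\,\P(M).
\end{equation}

\medskip\noindent
\emph{For the rest of the paper, $M$ is the set of all manipulation points,
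$\delta=\sqrt n\,\P(M)$, and $H_i=H_i(x_{-i})$ is the range of
$f(\cdot,x_{-i})$.} Thus $f(x)=\tp_{H_i}(x_i)$ for every $i$ and every
$x\notin M$. We regard $f$ as a function of the utilities.

\begin{lemma}\label{lem:tools}
The following estimates hold.
\begin{enumerate}[(a)]
\item $\cE(f)\lesssim\delta$.
\item Let $C\subseteq[q]$, and let $a\in C$ be chosen as a function of $u(C)$.
Let $\mathcal G$ be generated by $u(C)$ and the comparisons
$1_{\{u_i(d)>u_i(a)\}}$ for $i\in[n]$, $d\notin C$. Then
$\E\Var(1_{\{f=a\}}\mid\mathcal G)\lesssim\delta$.
\item Let $B\subseteq[q]$, and obtain $u'$ from $u$ by resampling $u(B)$. The
probability that $f(u)$ and $f(u')$ are distinct and both outside $B$ is
$O(\sqrt\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each application of Lemma~\ref{lem:smooth}, $F_i$ is obtained from $F$ by
replacing $f$ with $\tp_{H_i}(x_i)$.

For (a), apply \eqref{eq:smooth} to $F=(f_a)_a$ and
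$\mathcal C_i=\{(h_a)_a:P_ah_a=h_a\text{ for all }a\}$.

For (b), condition on $\mathcal G$. The voters remain independent, and the
indicator of $\tp_{H_i}(x_i)=a$ no longer depends on voter $i$. So we may let
$\mathcal C_i$ be the constants. Then \eqref{eq:smooth} bounds the conditional
variance by $64\sqrt n\,\P(M\mid\mathcal G)$, and we average.

For (c), let $S,S'$ partition $[q]\setminus B$, and work conditionally on
$u([q]\setminus B)$. The indicator of $\tp_{H_i}(x_i)\in S$ decreases in
$u_i(B)$, and likewise for $S'$. Let $\mathcal C_i$ be the cone of decreasing
functions. Put $U_i=N_\rho^{-i}f_S(\cdot,u_{-i})$ and
$V_i=N_\rho^{-i}f_{S'}(\cdot,u_{-i})$, and let $z_i,z_i'$ be their distances
from $\mathcal C_i$. The Efron--Stein decomposition gives
\[
\Cov(f_S,f_{S'})=\int_0^1\sum_i\E\Cov(U_i,V_i)\,2\rho\,d\rho ,
\]
and similarly for the two variances. The points of $\mathcal C_i$ nearest to
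$U_i$ and $V_i$ have nonnegative covariance by Harris' inequality. Also
$z_i\le\sd(U_i)$, where $\sd$ denotes standard deviation. Therefore
\[
\Cov(U_i,V_i)\ge-z_i\sd(V_i)-2z_i'\sd(U_i).
\]
By Cauchy--Schwarz and Lemma~\ref{lem:smooth}, still conditionally,
\[
\P(f\in S)\P(f\in S')=-\Cov(f_S,f_{S'})\lesssim\big(\sqrt n\,\P(M)\big)^{1/2}.
\]
Removing the conditioning gives
$\P(f(u)\in S,\ f(u')\in S')\lesssim\sqrt\delta$. Averaging over a uniformly
random partition proves (c).
\end{proof}

\section{Nested Sets and the Second Theorem}\label{sec:nested}

The main step is to find a voter to whom Lemma~\ref{lem:dict} can be applied.

\begin{proposition}\label{prop:nested}
There is an absolute constant $K$ with the following property. Suppose that
$[q]$ is partitioned into classes $A,B,C$ with $\mu_A,\mu_B,\mu_C\ge t>0$, and
that $\delta\le t^K$. Then $\P(|H_i|\ge3)\ge t^K$ for some $i$.
\end{proposition}

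\begin{proof}
Put
\[
\theta=t^3/28,\qquad\kappa=c_1\theta^6,\qquad\omega=t^{K/8}\ge\delta^{1/8},
\]
where $c_1$ is a sufficiently small absolute constant. As $t\le1/3$, a large
choice of $K$ ensures $\omega\le\kappa^5$. Write $u=(\alpha,\beta,\gamma)$ for
$(u(A),u(B),u(C))$, and $|\cdot|$ for the measure of a set of utilities.

\medskip\noindent\emph{Step 1: one class leaves all three outcomes open.}
Call $\gamma$ \emph{rich} if, given $\gamma$, each class wins with probability
at least $\theta$. We claim that, after renaming the classes,
$\P(\gamma\text{ is rich})\ge\theta$.

Take independent $u^k=(\alpha_k,\beta_k,\gamma_k)$, $k=1,2,3$. With probability
at least $t^3$, their outcomes lie in $A,B,C$ respectively. By symmetry we may
assume that with probability at least $t^3/3$ this happens together with
$f(\alpha_1,\beta_2,\gamma_3)\in A$. Comparing with $u^2$,
Lemma~\ref{lem:tools}(c) shows that $f(\alpha_2,\beta_2,\gamma_3)$ then lies in
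$B\cup C$, apart from an event of probability $O(\sqrt\delta)$.

If it lies in $B$, the two mixed points and $u^3$ share $\gamma_3$ and have
outcomes in three different classes. If it lies in $C$, the same is true of the
two mixed points and $u^2$, which share $\beta_2$. One of these cases has
probability at least $t^3/7=4\theta$; rename the classes so that the shared
block is $\gamma$. Each of the three points is uniform given $\gamma$. So for
each of them, the probability that it lands in its specified class while that
class has conditional probability below $\theta$ is at most $\theta$. The claim
follows.

\medskip\noindent\emph{Step 2: rectangles.}
For $u=(\alpha,\beta,\gamma)$ define
\[
X=\{\alpha^*:f(\alpha^*,\beta,\gamma)\in C\},\qquad
Y=\{\beta^*:f(\alpha,\beta^*,\gamma)\in C\}.
\]
Take fresh $\alpha^*,\beta^*$ and apply Lemma~\ref{lem:tools}(c) to the four
sides of the square $\{\alpha,\alpha^*\}\times\{\beta,\beta^*\}$. Suppose that
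none of the four exceptional events occurs and that $f(u)\in C$. If
$\alpha^*\in X$, then $f(\alpha^*,\beta^*,\gamma)\in B\cup C$. If
$\alpha^*\notin X$, then $f(\alpha^*,\beta,\gamma)\in A$, and so
$f(\alpha^*,\beta^*,\gamma)\in A\cup B$. The same reasoning applies to $Y$.
Thus, with error probability $O(\sqrt\delta)$, if $f(u)\in C$ then
\begin{equation}\label{eq:rect}
f(\alpha^*,\beta^*,\gamma)\in
\begin{cases}
C&\text{if }\alpha^*\in X,\ \beta^*\in Y,\\
A&\text{if }\alpha^*\notin X,\ \beta^*\in Y,\\
B&\text{if }\alpha^*\in X,\ \beta^*\notin Y,\\
A\cup B&\text{otherwise.}
\end{cases}
\end{equation}

Let $p_a=\P(f=a\mid\gamma)$, let $a(\gamma)$ maximize $p_a$ over $C$, and let
$\nu=\sum_{a\in C\setminus\{a(\gamma)\}}p_a$. Then
$\nu^2\le\sum_{a\ne b\in C}p_ap_b$. Lemma~\ref{lem:tools}(c), applied to
$A\cup B$, gives $\E\nu\lesssim\delta^{1/4}$. By Lemma~\ref{lem:tools}(b),
$f_C$ is within squared distance $O(\delta^{1/4})$ of a function of $\gamma$
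and the comparisons with $a(\gamma)$.

Let $v_i=u_i(f(u))$ be voter $i$'s utility for the winner. Call $u$
\emph{good} if
\begin{enumerate}[(i)]
\item $\gamma$ is rich and $f(u)=a(\gamma)$;
\item \eqref{eq:rect} fails on a set of $(\alpha^*,\beta^*)$ of measure at most
$\omega$;
\item each of $1_X$ and $1_Y$ is within $\sqrt\omega$ in $L^2$ of a function
that depends only on which utilities of each voter $i$ exceed $v_i$.
\end{enumerate}
By Step~1 and Markov's inequality,
$\P(u\text{ is good})\ge\theta^2-O(\omega)\ge\theta^2/2$. For good $u$, (i) and
(ii) show that $|X|,|Y|\in[\theta/2,1-\theta/2]$. So $1_X$ and $1_Y$ have
variance at least $\theta/4$.

Let $u'$ be an independent copy of $u$, with associated $\gamma',X',Y',v'$. Put
$d_X=|X\triangle X'|$ and $e_X=|X|-|X'|$, and define $d_Y,e_Y$ likewise. Then
\[
d_Xd_Y-e_Xe_Y=2|X'\setminus X|\,|Y\setminus Y'|+2|X\setminus X'|\,|Y'\setminus Y|.
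\]
Suppose that $f(u),f(u')\in C$. On $(X'\setminus X)\times(Y\setminus Y')$,
\eqref{eq:rect} puts the outcome in $A$ at $\gamma$ and in $B$ at $\gamma'$.
Such a change has probability $O(\sqrt\delta)$ by Lemma~\ref{lem:tools}(c). The
other product is symmetric. Hence, outside a set of pairs of measure
$O(\omega)$, good $u,u'$ satisfy
\begin{equation}\label{eq:nest}
d_Xd_Y-e_Xe_Y\le\omega .
\end{equation}

\medskip\noindent\emph{Step 3: nearby sets have nearby thresholds.}
Put
\[
\ell_i=\Big|\log\frac{v_i}{1-v_i}-\log\frac{v_i'}{1-v_i'}\Big|,\qquad
\ell_T=\sum_{i\in T}\ell_i .
\]
The indicators that a uniform variable exceeds $v_i$ and $v_i'$ have
correlation $e^{-\ell_i/2}$. Suppose that $\varphi$ depends only on comparisons
with $v$, and $\varphi'$ only on comparisons with $v'$. Expanding in products of
the centered indicators shows that $\varphi^{=T}$ and $\varphi'^{=T}$ have
correlation at most $e^{-\ell_T/2}$. Therefore
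\[
\|\varphi-\varphi'\|^2\ge\sum_T(1-e^{-\ell_T})\|\varphi^{=T}\|^2 .
\]
Given a good $u$, let $\mathsf S$ be a random nonempty set of voters with
$\P(\mathsf S=T)$ proportional to $\|1_X^{=T}\|^2$. Define $\mathsf T$ from $Y$
in the same way, independently. By (iii), good $u,u'$ satisfy
\begin{equation}\label{eq:far}
d_X\ge\frac\theta8\E_{\mathsf S}\min(1,\ell_{\mathsf S})-O(\sqrt\omega),\qquad
d_Y\ge\frac\theta8\E_{\mathsf T}\min(1,\ell_{\mathsf T})-O(\sqrt\omega).
\end{equation}

We also claim that for fixed $u$, distinct voters $i,j$, and $\lambda\le1$,
\begin{equation}\label{eq:anti}
\P_{u'}(\ell_i\le\lambda)\lesssim\lambda+\delta,\qquad
\P_{u'}(\ell_i\le\lambda,\ \ell_j\le\lambda)\lesssim\lambda^2+\delta .
\end{equation}
Indeed, condition on $u'_{-i}$. Outside $M$, $v_i'$ is the largest of the
$k=|H_i|$ utilities $u_i'(a)$, $a\in H_i$. This maximum is independent of the
alternative attaining it. In the variable $\log(p/(1-p))$ its density is
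$kp^k(1-p)\le1$. So for any set $S$ determined by $u'_{-i}$,
\[
\P(\ell_i\le\lambda,\ f(u')\in S)\le2\lambda\P(f(u')\in S)+O(\P(M)).
\]
Taking $S=[q]$ gives the first bound. The event $\ell_j\le\lambda$ has the form
$f(u')\in S$ with $S$ determined by $u_j'$, which gives the second.

\medskip\noindent\emph{Step 4: many pairs of rectangles are close.}
Divide the range $[0,2]$ of $|X|+|Y|$ into at most $3/\kappa$ intervals of
length at most $\kappa$. By Cauchy--Schwarz, with probability at least
$\theta^4\kappa/12$ both $u$ and $u'$ are good and $|e_X+e_Y|\le\kappa$.

If a good pair has $d_X\le\kappa^2$, then \eqref{eq:far} shows that
$\ell_{\mathsf S}\le18\kappa^2/\theta$ with probability at least $1/2$ over
$\mathsf S$. The set $\mathsf S$ is nonempty and independent of $u'$. By
\eqref{eq:anti}, such pairs have measure $O(\kappa^2/\theta)$. The same holds
for $d_Y$. Discard these pairs and those violating \eqref{eq:nest}. For small
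$c_1$, a set of measure at least $\theta^4\kappa/24$ remains.

A remaining pair has $d_Xd_Y>\kappa^4\ge2\omega$, and hence
$e_Xe_Y\ge d_Xd_Y/2$. Since $|e_X|\le d_X$ and $|e_Y|\le d_Y$, the numbers
$e_X,e_Y$ have the same sign, $|e_X|\ge d_X/2$ and $|e_Y|\ge d_Y/2$. Thus
$d_X+d_Y\le2\kappa$. We can therefore fix a good $u$ for which
\[
\mathcal N=\{u'\text{ good}:d_X+d_Y\le2\kappa\}
\qquad\text{has}\qquad|\mathcal N|\ge\theta^4\kappa/24 .
\]

\medskip\noindent\emph{Step 5: a single voter.}
Let $\lambda=68\kappa/\theta$. For $u'\in\mathcal N$, \eqref{eq:far} and
Markov's inequality show that $\ell_{\mathsf S},\ell_{\mathsf T}\le\lambda$
with probability at least $3/4$. Suppose that $\mathsf S\cup\mathsf T$ contained
two voters with probability at least $1/2$. Then \eqref{eq:anti} would give
$|\mathcal N|/4\lesssim\lambda^2+\delta$, that is,
$\theta^4\kappa\lesssim\kappa^2/\theta^2$. This is false for small $c_1$. Hence
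\[
\sum_i\P(\mathsf S=\{i\})\P(\mathsf T=\{i\})\ge1/2 .
\]
By Cauchy--Schwarz, this sum is at most the square root of its largest term. So
for some $i$ both probabilities are at least $1/4$, and
$\|1_X^{=\{i\}}\|,\|1_Y^{=\{i\}}\|\ge\sqrt\theta/4$. For $u'\in\mathcal N$, the
corresponding norms for $X'$ and $Y'$ are at least
$\sqrt\theta/4-\sqrt{2\kappa}\ge\sqrt\theta/5$.

Let $\Lambda=(1-\E_{u_i(A)})(1-\E_{u_i(B)})$, where the subscripts indicate the
variables averaged over. For $u'\in\mathcal N$ we have
$\|\Lambda1_{X'\times Y'}\|\ge\theta/25$, and (ii) gives
$\|\Lambda f_C(\cdot,\cdot,\gamma')\|\ge\theta/26$. Consequently
\[
\|\Lambda f_C\|^2\gtrsim\theta^2|\mathcal N|\gtrsim\theta^6\kappa .
\]
On the other hand, if $H_i$ has at most two elements, then the indicator of
$\tp_{H_i}(x_i)\in C$ cannot depend on both $u_i(A)$ and $u_i(B)$, so $\Lambda$
annihilates it. Thus $\|\Lambda f_C\|\le\P(|H_i|\ge3)^{1/2}+\sqrt\delta$. We
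conclude that $\P(|H_i|\ge3)\gtrsim\theta^6\kappa\gtrsim t^{36}$. For large $K$
this gives the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

\begin{proof}
Order the alternatives so that $\mu_1\ge\mu_2\ge\cdots$. Then
$\eta=\sum_{k\ge3}\mu_k$, and each residue class modulo $3$ wins with
probability at least $\mu_3+\mu_6+\cdots\ge\eta/3$. If $\eta>0$, apply
Proposition~\ref{prop:nested} with $t=\eta/3$. Either $\delta>t^K$, or some
voter has $\P(|H_i|\ge3)\ge t^K$. In the second case Lemmas~\ref{lem:dict}
and~\ref{lem:tools}(a) give $t^K\eps\lesssim\delta$. So in all cases
\begin{equation}\label{eq:eta}
\eta^K\eps\lesssim\delta .
\end{equation}
This already proves the neutral bound, since there $\eta\ge1/3$.

We next show that $\eps\lesssim\delta+\eta$. Lemma~\ref{lem:tools}(b) with
$C=\{a\}$ says that $\|(1-P_a)f_a\|^2\lesssim\delta$. Since
$\|f_1+f_2-1\|^2=\eta$, Lemma~\ref{lem:angle}(a) gives
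$\|(1-E_{12})f_1\|^2\lesssim\delta+\eta$. By rounding, $f_1$ is within
$O(\delta+\eta)$ of a Boolean function $G$ of $x^{12}$.

Partition the profiles into $n$-dimensional cubes by letting each voter
interchange the positions of $1$ and $2$, adjacent or not. The indicator of
$\tp_{H_i}(x_i)=1$ increases along each edge in direction $i$, so every
decreasing edge of $f_1$ meets $M$. By \eqref{eq:CS}, $f_1$ is on average within
$O(\delta)$ of an increasing function on these cubes. Hence $G$ is within
$O(\delta+\eta)$ of an increasing function of $x^{12}$. This proves
$\eps\lesssim\delta+\eta$.

It follows that $\eps\lesssim\delta$ or $\eps\lesssim\eta$. Together with
\eqref{eq:eta}, either alternative gives $\eps^{K+1}\lesssim\delta$. Therefore
$\eps\max(\eps,\eta)^K\lesssim\delta=\sqrt n\,\P(M)$.
\end{proof}

\section{Open problems}\label{sec:open}

\begin{itemize}
\item Is every $f$ manipulable with probability at least $c\,\eps^2/\sqrt n$,
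with $c$ independent of $q$? Theorem~\ref{thm:A} proves this for bounded $q$,
and Theorem~\ref{thm:B} proves it for functions bounded away from $\TWO$. The
remaining case is that of many alternatives, all but two of which together win
rarely.
\item Our examples exceed the lower bounds by a factor $\sqrt{\log(1/\eps)}$.
Can the lower bounds be improved by this factor?
\item What is the correct power of $q$ for $2$-manipulations? For neutral
functions and arbitrary manipulations, can the lower bound be made to grow with
$q$, a possibility raised in \cite{IKM}?
\end{itemize}

\end{document}
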